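\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}^{N}}
\newcommand{\GNN}{G^{N\!N}}
\newcommand{\rt}{\mathfrak{a}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\qq}{\mathsf{q}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\jxi}{\langle\xi\rangle}
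\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\medskip\noindent\underline{\textbf{#1}}\par\nopagebreak\smallskip\noindent}
\def\epsilon{\varepsilon}

\begin{document}
\title{\textbf{The lifespan of meteo and landslide tsunamis over a large topography}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the gravity water waves equations forced by a surface pressure and a moving bottom. For a forcing of order one, B. Melinand proved that the solution exists for a time $\max(\epsilon,\beta^2)^{-1/2}$, where $\epsilon$ and $\beta$ measure the waves and the topography. We show that, for a fixed shallowness, it exists for a time $\epsilon^{-2/3}|\log\epsilon|^{1/3}$, and for a time $\epsilon^{-2}|\log \epsilon|$ when the forcing is weak or absent. This holds in one and two horizontal dimensions, with the same regularity, for every $\beta\le 1$, and whether or not the bottom traps waves. The dependence on the shallowness is explicit. In one horizontal dimension we also show that, over every smooth non flat bottom, our energy bound fails if the exponent $2/3$ is increased.
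\end{abstract}

\section{Introduction}

\subsection{Presentation of the problem}

A storm or a submarine landslide that stays in phase with the waves it creates keeps giving them energy, and their size can grow linearly in time. This is the mechanism of the Proudman resonance. We ask how long the nonlinear equations can be solved under such a forcing.

Let $d=1$ or $2$, and take the gravity and the reference depth equal to one. The fluid is ideal and irrotational and fills $\{(x,z)\in\R^{d+1},\ -1+b(t,x)<z<\zeta(t,x)\}$. The bottom $b$ and the surface pressure $P$ are given. The velocity potential $\Phi$ is harmonic, is equal to $\psi$ at the surface, and satisfies $\partial_z\Phi-\nabla b\cdot\nabla\Phi=\partial_tb$ at the bottom. Let $V$ and $w$ be the horizontal and vertical velocities at the surface, so that $V=\nabla\psi-w\nabla\zeta$. The Dirichlet-Neumann and Neumann-Neumann operators are defined by $w-V\cdot\nabla\zeta=G[\zeta,b]\psi+\GNN[\zeta,b]\partial_tb$, and the water waves equations read
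\begin{equation}\label{ww}
\left\{\begin{aligned}
&\partial_t\zeta=G[\zeta,b]\psi+\GNN[\zeta,b]\partial_tb,\\
&\partial_t\psi+\zeta+\KK=-P,\qquad \KK:=\tfrac12|\nabla\psi|^2-\tfrac12(1+|\nabla\zeta|^2)w^2 .
\end{aligned}\right.
\end{equation}
Their dimensionless version (Section \ref{s:model}) involves the nonlinearity $\epsilon$, the size $\beta$ of the topography and the shallowness $\mu$.

Local wellposedness without forcing goes back to S. Wu (\cite{Wu1,Wu2}) in infinite depth and to D. Lannes (\cite{La}) in finite depth. B. Alvarez-Samaniego and D. Lannes obtained the time $1/\max(\epsilon,\beta)$ uniformly in $\mu$ (\cite{AL}). T. Iguchi allowed the bottom to move (\cite{Ig}). B. Melinand added a surface pressure and, for a forcing of size $F$, obtained the existence times
\begin{equation}\label{old}
\min\Big(\frac1{\max(\epsilon,\beta)},\frac1F\Big)\qquad\text{and}\qquad\frac1{\sqrt{\max(\epsilon,\beta^2)}}
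\end{equation}
(Theorems 2.3 and 2.4 in \cite{Me}). Both are of order one when $\beta=1$. Over a large fixed topography, the time $1/\epsilon$ was reached by D. Bresch and G. M\'etivier for the shallow water equations (\cite{BM}) and by B. M\'esognon-Gireau for water waves with surface tension (\cite{MG}). Recently, T. Fradin and B. Melinand treated this time scale without surface tension (\cite{FM}). Longer times are known when the bottom is flat or absent. We mention the lifespan $\epsilon^{-2}$ of B. Harrop-Griffiths, M. Ifrim and D. Tataru for $d=1$ (\cite{HIT}), the global solutions of X. Wang for $d=2$ and localized data (\cite{Wa}), and the work of F. Zheng on non localized data (\cite{Zh}). These results use normal forms for translation invariant equations. A large topography destroys this invariance. It makes three-wave interactions resonant, and it may trap waves.

We prove that, for fixed $\mu$ and any $\beta\le1$, \eqref{old} can be replaced by
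\[
\min\Big(\frac{|\log\epsilon|}{\epsilon^2},\ \frac{|\log\epsilon|^{1/3}}{(\epsilon F)^{2/3}}\Big).
\]
The proof rests on three observations. First, the physical energy controls the bounded frequencies, and the short waves hardly feel the bottom and disperse. Hence the physical energy controls the H\"older norms of the solution in time average, without any loss. Second, the commutator of the linear equations with a translation is a Hilbert-Schmidt operator. The terms that a normal form cannot remove are therefore localized by a fixed square integrable weight, and a Morawetz estimate for the short waves absorbs most of them. Third, what remains is a slow current over the topography, whose integrals in time are small.

Several tools are borrowed. The paralinearization follows T. Alazard, G. M\'etivier, N. Burq and C. Zuily (\cite{AM,ABZ}). We use the normal forms of J. Shatah (\cite{Sh}), order by order reductions in the spirit of \cite{BD}, and symbol smoothing as in \cite{Ta}. Quartic energy inequalities are combined with Strichartz estimates in \cite{Zh}. Our positive commutator is in the spirit of S. Doi (\cite{Do}), averaged over its center as in \cite{CKSTT}. Other sources are indicated where they are used.

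The paper has two parts. In Section \ref{s:existence} we state the results and prove the existence theorem. In Section \ref{s:blocking} we show that the slow current is a true obstruction when $d=1$. Appendix \ref{a:laplace} is about the Laplace problem, Appendix \ref{a:DN} is about the Dirichlet-Neumann operator, and Appendix \ref{a:estimates} lists the standard estimates that we need.

\subsection{Notations}

We write $|\cdot|_2$ and $(\cdot,\cdot)$ for the norm and the scalar product of $L^2(\R^d)$, $C^s$ for the H\"older-Zygmund spaces, and $\dot H^s=\{\psi\in L^2_{\rm loc},\ \nabla\psi\in H^{s-1}\}$. The notation $O_E(m)$ stands for a term of norm at most $Cm$ in $E$, and $O_{H^\infty}(m)$ means $O_{H^k}(m)$ for all $k$. An operator is \emph{smoothing} if it maps $H^{-k}$ to $H^k$ for all $k$. We put $D=-i\nabla$ and $\jxi=(1+|\xi|^2)^{1/2}$. We fix a radial $\chi\in C_c^\infty(\R^d;[0,1])$ equal to one for $|\xi|\le2$, and a smooth positive radial function $\Lambda$ equal to $|\xi|^{1/2}$ for $|\xi|\ge1$. We also write $\Lambda$ for $\Lambda(D)$, and we set
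\[
\pp:=\min(|D|,|D|^{1/2}).
\]
The paradifferential operators $T_e$, the remainder $\RR$, the symbol classes $S(m)$ and $S_0(m)$ and the product $\#$ are recalled in Appendix \ref{a:estimates}.

\section{Large time existence of the water waves equations}\label{s:existence}

\subsection{The model}\label{s:model}

The dimensionless equations of \cite{Me} are
\begin{equation}\label{wwadim}
\left\{\begin{aligned}
&\partial_t\zeta-\frac1\mu G_\mu[\epsilon\zeta,\beta b]\psi=\frac\beta\epsilon\GNN_\mu[\epsilon\zeta,\beta b]\partial_tb,\\
&\partial_t\psi+\zeta+\frac\epsilon2|\nabla\psi|^2-\frac\epsilon{2\mu}(1+\epsilon^2\mu|\nabla\zeta|^2)w^2=-P,
\end{aligned}\right.
\qquad w=\mu\frac{\partial_t\zeta+\epsilon\nabla\zeta\cdot\nabla\psi}{1+\epsilon^2\mu|\nabla\zeta|^2},
\end{equation}
where $G_\mu$ and $\GNN_\mu$ are associated with $\mu\Delta+\partial_z^2$, and $\partial_t\zeta$ in $w$ is given by the first equation. In \cite{Me} the bottom is split as $b=b_0+\lambda b_m$, and the source term $\frac\beta\epsilon\partial_tb$ is then $\frac{\beta\lambda}\epsilon\partial_tb_m$. System \eqref{wwadim} says exactly that
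\begin{equation}\label{scaling}
(t,x)\mapsto\big(\epsilon\zeta,\ \epsilon\mu^{-1/2}\psi,\ \beta b,\ \epsilon P\big)(\sqrt\mu\,t,\sqrt\mu\,x)
\end{equation}
solves \eqref{ww}. In particular \eqref{ww} is the case $\epsilon=\beta=\mu=1$.

\subsection{Notations and statement of the main results}

Throughout, $N\ge d+3$ is an integer, $b\in W^{3,\infty}(\R^+;H^N)$ and $P\in W^{1,\infty}(\R^+;\dot H^{N+1})$. This is the regularity assumed in \cite{Me}. For $U=(\zeta,\psi)$ we use the energy of that paper,
\[
\E(U)=|\mathfrak P\psi|_{H^{3/2}}^2+\sum_{|\alpha|\le N}\big(|\partial^\alpha\zeta|_2^2+|\mathfrak P\psi_{(\alpha)}|_2^2\big),\quad
\psi_{(\alpha)}=\partial^\alpha\psi-\epsilon w\partial^\alpha\zeta,\quad \mathfrak P=\frac{|D|}{\sqrt{1+\sqrt\mu|D|}},
\]
and the space $E^N_T$ of those $U\in \mathcal C([0,T];H^{d+2}\times\dot H^2)$ for which $\E(U)$ is bounded. We define $\E_\mu$ in the same way, with first term $|\langle\sqrt\mu D\rangle^{3/2}\mathfrak P\psi|_2^2$ and with a factor $\mu^{|\alpha|}$ in the sum. For fixed $\mu$ it is equivalent to $\E$. The size of the forcing is
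\[
F:=\frac\beta\epsilon|\partial_tb|_{W^{2,\infty}_tH^N_x}+|\nabla P|_{W^{1,\infty}_tH^N_x}.
\]
(In \eqref{old}, only the $L^\infty_t$ norms enter $F$, and the other time derivatives enter the constants.)

\begin{thm}\label{main}
Let $d\in\{1,2\}$, $N\ge d+3$ and $A,h_{\min},\mu_{\max},\delta>0$. There exist $\epsilon_0,c>0$, depending only on these quantities, with the following property. Let $0<\epsilon\le\epsilon_0$, $0<\beta\le1$, $\epsilon^{4/(d+1)}\le\mu\le\mu_{\max}$ and $U^0\in E^N_0$, and assume that
\[
1-\beta b(0,\cdot)\ge h_{\min},\qquad \E(U^0)+|b(0,\cdot)|_{H^N}+F\le A .
\]
Then \eqref{wwadim} has a unique solution $U\in E^N_T$ with initial data $U^0$, where
\[
T=c\min\Big(\Theta,\Big(\frac\Theta{F^2}\Big)^{1/3}\Big),\qquad \Theta:=\frac{\mu^{(d+1)/2}}{\epsilon^2}\log\frac1\epsilon .
\]
Moreover $\sup_{[0,T]}\E_\mu(U)^{1/2}\le\epsilon^{-\delta}(1+FT)$.
\end{thm}

For every $\beta$ and $F$, this time is much longer than both times in \eqref{old} as soon as $\mu\ge\epsilon^{1/(d+1)}$. Without forcing it is much longer than $1/\epsilon$ as soon as $\mu\ge\epsilon^{2/(d+1)}$, which for $d=1$ includes the Boussinesq regime $\mu=\epsilon$. In shallower water, the results of \cite{Me,FM}, which are uniform in $\mu$, may give a longer time.

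Theorem \ref{main} is a rescaled form of a statement on \eqref{ww}. Except in its proof and in Remark \ref{r:sharp}, we take $\epsilon=\beta=\mu=1$ from now on, and we write $f$ for the corresponding value of $F$. We put $b_0=b(0,\cdot)$, $b_1=b-b_0$, $h_0=1-b_0$, and we assume that for some $M\geq 1$
\begin{equation}\label{H}
1/M\le h_0\le M,\qquad |\nabla b_0|_{H^{N-1}}\le M .
\end{equation}

\begin{thm}\label{mainphys}
For all $N\ge d+3$, $M\ge 1$ and $\delta>0$ there exist $a_0,c>0$ such that, if \eqref{H} holds, $U^0\in E^N_0$ and
\[
0<a\le a_0,\qquad a^{-2}\le T\le c\,a^{-2}\log(1/a),\qquad \E(U^0)^{1/2}+fT\le a,
\]
then \eqref{ww} has a unique solution $U\in E^N_T$ with data $U^0$, and $\sup_{[0,T]}\E(U)^{1/2}\le a^{1-\delta}$.
\end{thm}

The second result shows that the Sobolev norms can grow quickly after the time $a^{-2}$.

\begin{thm}\label{sharp}
Let $d=1$ and let $b_0\in H^\infty(\R)$ be nonzero, with $\sup b_0<1$. There exists $\kappa_0>0$, and for each $N\ge6$ a constant $C$, with the following property. If $a$ is small enough, $2\le K\le a^{-\kappa_0}$ and $0<\varsigma\le a$, there exist $b$, $P$ and $U^0$ with
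\[
b(0,\cdot)=b_0,\qquad f\le Ca^3,\qquad \E(U^0)^{1/2}\le C\varsigma,
\]
such that any solution $U\in E^N_{Ka^{-2}}$ of \eqref{ww} with data $U^0$ satisfies
\[
\sup_{[0,Ka^{-2}]}\E(U)^{1/2}\ge C^{-1}\min(1,K^{2N}\varsigma).
\]
\end{thm}

\begin{remark}\label{r:sharp}
Take $\mu=\beta=1$ in \eqref{wwadim}, $\epsilon^2\le F\le1$, $a^3=\epsilon F$, $\varsigma=\epsilon$ and $K=a^{-\kappa}$, with $0<\kappa\le\kappa_0$ and $2N\kappa\ge3$. Then data of size one and a forcing of size $F$ can bring $\E(U)^{1/2}$ to the size $1/\epsilon$ before the time $(\epsilon F)^{-(2+\kappa)/3}$, unless the solution has ceased to exist. So for $d=1$, Theorem \ref{main} becomes false for large $N$ if $(\epsilon F)^{-2/3}$ is replaced by a larger power. This concerns the energy bound, and we do not prove that a singularity forms. We do not claim that the logarithm, the power of $\mu$, or the exponent for $d=2$ is optimal.
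\end{remark}

We use the following form of Theorem 2.3 and Proposition 2.5 in \cite{Me}. Let $\rt=1+\partial_tw+V\cdot\nabla w$ be the Rayleigh-Taylor coefficient. If $U^0\in E^N_0$, and if the depth and $\rt$ have positive lower bounds initially, then \eqref{ww} has a unique solution in $E^N_T$. The time $T>0$ depends only on these lower bounds, on the norms of $b$ and $P$, and on an upper bound for $\E(U^0)$. Moreover $\nabla\psi$ is bounded in $H^{N-1}$.

\subsection{Controls given by the physical energy}

We fix $r=13/4$ and $N'=N-1/8$. Note that $N'-d/2\ge r+1/8$. We introduce
\[
\theta=\pp\psi,\qquad\omega=\psi-T_w\zeta,\qquad\|U\|=|\zeta|_{H^N}+|\pp\omega|_{H^N}.
\]

\begin{lemma}\label{norms}
Assume that $|\zeta|_{H^{N'}}+|b_1|_{W^{1,\infty}}$ is small and $f\le1$. If $|\nabla\psi|_{H^{N'-1}}\le1$, then $\E(U)^{1/2}+|\nabla\psi|_{H^{N-1}}\lesssim\|U\|$. If $\E(U)$ is small, then $\|U\|+|\nabla\psi|_{H^{N-1}}\lesssim\E(U)^{1/2}$.
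\end{lemma}

\begin{proof}
We have $\psi-\omega=T_w\zeta$ and $\psi_{(\alpha)}-\partial^\alpha\omega=[\partial^\alpha,T_w]\zeta-(w-T_w)\partial^\alpha\zeta$. These are bounded, in $H^N$ and $H^{1/2}$ respectively, by $C|w|_{H^{N'-1}}|\zeta|_{H^N}$. Proposition \ref{laplace} gives $|w|_{H^{N'-1}}\lesssim|\nabla\psi|_{H^{N'-1}}+f$, and $\pp$ is comparable to $\mathfrak P$. Both claims follow, the second one by absorption.
\end{proof}

Until the end of Section \ref{s:energy} we work under the hypotheses of Theorem \ref{mainphys}. We may assume $\delta\le1/320$. Constants depend only on $d,N,M,\delta$, and $a$ is small. We consider a solution $U\in E^N_{T'}$, $T'\le T$, such that on $[0,T']$
\begin{equation}\label{boot}
|\zeta|_{H^{N'}}+|\nabla\psi|_{H^{N'-1}}\le\bar a:=a^{1-\delta}.
\end{equation}
We have $f\le a^3$, $|b_1|_{H^N}\le a$, $\bar a^2\le a^{3/2}$ and $\bar a^3\le a^2$. We define
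\[
\cc(t)=a+|\zeta|_{C^r}+|\theta|_{C^{r-1/2}}\lesssim\bar a,\qquad\nn(t)=a+\|U\|.
\]
By Proposition \ref{rest}, $G_0:=G[0,b_0]=\pp\MM\pp$, where $\MM-1$ is smoothing. We define $\NN=(\NN_1,\NN_2)$ by
\begin{equation}\label{low}
\partial_t\zeta=\pp\MM\theta+\NN_1,\qquad\partial_t\theta=-\pp\zeta+\NN_2 .
\end{equation}

\begin{prop}\label{average}
We have $|\zeta|_2+|\theta|_2\lesssim a$. Furthermore $\int_I\cc^2\,dt\lesssim1$ for every interval $I\subset[0,T']$ of length at most $a^{-2}$.
\end{prop}

\begin{proof}
The physical energy $H=\frac12|\zeta|_2^2+\frac12(G[\zeta,b]\psi,\psi)$ is comparable to $|\zeta|_2^2+|\theta|_2^2$. By \eqref{shape}, its derivative with respect to $\zeta$ is $\zeta+\KK^S$, where $\KK^S$ is $\KK$ computed with $\partial_tb=0$. Using Proposition \ref{laplace}, we get
\[
\frac{dH}{dt}=(\zeta+\KK^S,\GNN\partial_tb)-(G\psi,P+\KK-\KK^S)+O(f\bar a^2)\lesssim f(\sqrt H+a).
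\]
Since $fT\le a$, the first claim follows. Then $Z_\pm=\zeta\pm i\theta$ satisfy
\begin{equation}\label{Z}
(\partial_t\pm i\Lambda)Z_\pm=\NN_1\pm i\NN_2+O_{H^\infty}(a),
\end{equation}
and $|\NN|_2\lesssim\bar a^2$ by Proposition \ref{laplace}. Let $\Delta_K$, $K\ge4$, be a dyadic block. By stationary phase, $e^{it\Lambda}\Delta_K$ maps $L^1$ to $L^\infty$ with norm $O(K^d|t|^{-1/2})$. The $TT^*$ argument gives $\|e^{it\Lambda}\Delta_Ky\|_{L^4_tL^\infty_x}\lesssim K|y|_2$.

Let $K\le a^{-1/40}$. The right-hand side of \eqref{Z}, localized by $\Delta_K$, is $O_{L^2}(K^{-20}a)$. So $\|\Delta_KZ_\pm\|_{L^4L^\infty}\lesssim Ka$ on each interval of length at most $K^{20}$. We cover $I$ by $O(a^{-2}K^{-20})$ such intervals and obtain, by H\"older's inequality,
\[
\int_I|\Delta_KZ_\pm|_\infty^2\,dt\lesssim a^{-2}K^{-20}\cdot K^{10}\cdot K^2a^2=K^{-8}.
\]
Since $r<4$, these blocks contribute $O(1)$ to $\|\cc\|_{L^2(I)}$. The frequencies above $a^{-1/40}$ contribute $O(a^{1/320}\bar a)=O(a)$ to $\cc$, by \eqref{boot}. The bounded frequencies contribute $O(a)$ too.
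\end{proof}

It remains to prove an energy inequality with rate $\cc^2$, and for this the quadratic terms have to be measured by $\cc$.

\begin{prop}\label{tame}
We have $|(V,w)|_{C^{r-1}}\lesssim\cc$, $|(V,w)|_{H^{N-1}}\lesssim\nn$, $|w-G_0\psi|_{C^{r-1}}\lesssim\cc^2$, and
\begin{gather}
|\NN|_{C^{7/4}}+|\NN|_{H^{-1}}\lesssim\cc^2,\qquad|\NN|_{H^{N-3/2}}\lesssim\cc\nn,\label{Nbound}\\
\rt=1-G_0\zeta+O_{W^{1,\infty}}(\cc^2),\qquad\partial_t\rt=-G_0^2\psi+O_{L^\infty}(\cc^2).\label{abound}
\end{gather}
Furthermore $G[\zeta,b]\psi=\pp\MM\tilde\theta$ with $|\tilde\theta-\theta|_2\lesssim a\cc$.
\end{prop}

\begin{proof}
The last claim follows from Proposition \ref{rest}. For $\iota=\min(1,\cc/\nn)$ the norms \eqref{iota} of $\zeta$ and $(\psi,\partial_tb)$ are $O(\cc)$. Hence Propositions \ref{laplace} and \ref{para} give the bounds on $V$ and $w$, and Cauchy's inequality shows that $w-G_0\psi$ is $O_{C^{r-1}}(\cc^2)$ and $O_{H^{N-3/2}}(\cc\nn)$. Now \eqref{Nbound} follows from
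\[
\NN_1=w-G_0\psi-V\cdot\nabla\zeta=\pp\MM(\tilde\theta-\theta)+\GNN\partial_tb,\qquad \NN_2=-\pp(P+\KK),
\]
\begin{equation}\label{K}
\KK=\tfrac12|V|^2+wV\cdot\nabla\zeta-\tfrac12w^2,
\end{equation}
and from $|\KK|_{H^{-1/2}}\lesssim\cc|(V,w)|_{H^{-1/2}}\lesssim\cc(a+\bar a^2)$.

We replace the time derivatives in $\rt$ and $\partial_t\rt$ by means of \eqref{ww}, and we apply Proposition \ref{laplace} with $s=N',N'-1,N'-2$. This shows that $\rt-1$ and $\partial_t\rt$ are holomorphic functions of $(\zeta,\psi,b_1)\in H^{N'}\times\dot H^{N'}\times W^{1,\infty}$ and of the forcing, with values in $H^{N'-2}\subset W^{1,\infty}$ and $H^{N'-3}\subset L^\infty$. The terms of degree at least three, and those containing the forcing, are $O(\bar a^3+f)=O(a^2)$. The linear terms are those of \eqref{abound}. Put $w_1=G_0\psi$ and $G'=-\pp\TT^*b_1\TT\pp$, with $\TT$ as in Appendix \ref{a:DN}. By \eqref{shape}, the quadratic part of $\rt$ is
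\[
G_0\big(\zeta G_0\zeta-\tfrac12w_1^2-\tfrac12|\nabla\psi|^2\big)+\zeta\Delta\zeta-w_1\Delta\psi+\nabla\psi\cdot\nabla w_1-G'\zeta .
\]
That of $\partial_t\rt$ is the derivative of this expression in the direction $(G_0\psi,-\zeta)$, plus $G_0\big(G_0(\zeta w_1)+\nabla\cdot(\zeta\nabla\psi)-G'\psi\big)$. The terms with $G'$ are $O_{H^\infty}(a^2)$. In the other terms we count $G_0$ as one derivative, since it maps $C^s\cap H^{-k}$ to $C^{s-1}\cap H^{-k-1}$. There are at most two derivatives in each term of $\rt$, and three in each term of $\partial_t\rt$. A factor carrying $j$ derivatives is $O(\cc)$ in $C^{r-j}\cap H^{-j}$, and $C^{r-j}$ multiplies $H^{-j'}$ when $j+j'\le3$. So these terms are $O(\cc^2)$ in $C^{r-2}$ and $C^{r-3}$ respectively.
\end{proof}

\subsection{The coefficients of the equations}

A \emph{word} is a finite product of the operators $\MM$, $\MM^{-1}$, $J_j:=(1-\chi(D))\Delta^{-1}\partial_j$, which count for order $0$, and $\pp$, $\partial_j\pp^{-1}$, which count for order $1/2$. Each word is a Fourier multiplier plus a smoothing operator. We denote by $\YY^k$ the space of linear combinations, with fixed coefficients, of expressions $\LL\zeta$ and $\LL\theta$, where $\LL$ is a word of order at most $k$. The dot is the time derivative along the linear flow,
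\[
(\LL\zeta)^{\textstyle\cdot}=\LL\pp\MM\theta,\qquad(\LL\theta)^{\textstyle\cdot}=-\LL\pp\zeta .
\]
It maps $\YY^k$ to $\YY^{k+1/2}$. The two main examples are $V_1:=\nabla\psi\in\YY^{1/2}$ and $\rt_1:=-G_0\zeta\in\YY^1$. For $y\in\YY^k$, Proposition \ref{average} and \eqref{Nbound} give
\begin{equation}\label{ysize}
|y|_{C^{11/4-k}}\lesssim\cc,\qquad|\partial_ty-\dot y|_{C^{7/4-k}}\lesssim\cc^2 .
\end{equation}

\begin{lemma}\label{weight}
There is a function $\mathsf w\ge0$, depending only on $b_0$, with $1\le\int\mathsf w\lesssim1$, such that $\rho:=\langle x\rangle^{-2}*\mathsf w$ satisfies $|\nabla b_0|\lesssim\rho^{1/2}$ and, for all words $\LL,\LL'$,
\[
|\LL[\partial_j,\MM]\LL'y|\le C_{\LL,\LL'}\,\rho^{1/2}|y|_2 .
\]
If $d=2$, then also $|\LL[\partial_j,\MM]y|\le C_\LL(1+k)\rho^{1/2}\|y\|_{2^k}$ for all $k\in\mathbb N$, with the norms of Proposition \ref{dimtwo}.
\end{lemma}

\begin{proof}
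If $K$ is a Hilbert-Schmidt operator from a Hilbert space to $L^2$, and $(e_n)$ is an orthonormal basis, then $|Ky|^2\le\mathsf w_K\|y\|^2$ almost everywhere, where $\mathsf w_K=\sum|Ke_n|^2$ has integral $\|K\|_{HS}^2$. A bounded operator from a Hilbert space to $L^\infty$, followed by the multiplication by an $L^2$ function, is Hilbert-Schmidt. By Proposition \ref{rest}, $[\partial_j,\MM]=-\TT^*(\partial_jb_0)\TT$. So the operators $\LL[\partial_j,\MM]\LL'$ are Hilbert-Schmidt on $L^2$. If $d=2$ and $\LL'=1$, Proposition \ref{dimtwo} shows that they are also Hilbert-Schmidt for the norms $\|\cdot\|_{2^k}$, uniformly in $k$. We enumerate these operators as $K_i$, $i\ge1$, and we call $C_i=C(i,M)$ a bound on all these norms. We set
\[
\mathsf w=e^{-|x|^2}+\sum_{1\le|\alpha|\le3}|\partial^\alpha b_0|^2+\sum_i2^{-i}C_i^{-2}\Big(\mathsf w_{K_i}+\sum_k(1+k)^{-2}\mathsf w_{K_i,2^k}\Big),
\]
the last sum being present only when $d=2$ and $\LL'=1$. Since $\partial^\alpha\LL$ is a word, the Sobolev inequality on unit balls gives the result.
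\end{proof}

We have $\rho\lesssim1$, $|\partial^\alpha\rho|\lesssim\rho$ and $\rho(x)\le2\langle x-x'\rangle^2\rho(x')$. So the powers of $\rho$ can be used as weights for symbols. Functions of $x$ are viewed as symbols.

The next proposition trades space derivatives for time derivatives, up to localized terms. It also isolates the slow current $V^\flat$.

\begin{prop}\label{coefficients}
(i) If $y\in\YY^k$, then $\partial_jy=\dot y'+e$ with $y'\in\YY^{k+1/2}$ and $e\in S_0(a\rho^{1/2})$.

\noindent(ii) There exist $y_0,y_j\in\YY^1$, $V^\flat\in S_0(a)$ and $E_j\in S_0(a\rho^{1/2})$ such that
\[
V_1=\dot y_0+V^\flat,\qquad\partial_jV_1=\dot y_j+E_j\qquad\text{modulo }S_0(a\cc).
\]
(iii) If $d=2$, then $\int_s^tV^\flat\in S_0(a|t-s|^{1/4})$ and $\int_s^tE_j\in S_0(a|t-s|^{1/4}\rho^{1/2})$.

\noindent(iv) If $d=1$, there are real functions $v_*(x)\in S_0(1)$ and $q^\flat(t,x)\in S_0(a)$ such that $v_*'\in S_0(\rho^{1/2})$ and
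\begin{gather*}
\Big|\int_s^tq^\flat\Big|\lesssim a|t-s|^{1/2},\qquad\int_s^t\partial_xq^\flat\in S_0(a),\\
\int_s^t(V^\flat-v_*q^\flat)\in S_0(a),\qquad\int_s^t(E_1-v_*'q^\flat)\in S_0(a\rho^{1/2}).
\end{gather*}
\end{prop}

\begin{proof}
Point (i) follows from Lemma \ref{weight} and the identities
\[
\partial_j\LL\zeta=-(\LL\partial_j\pp^{-1}\theta)^{\textstyle\cdot}+[\partial_j,\LL]\zeta,\qquad
\partial_j\LL\theta=(\LL\MM^{-1}\partial_j\pp^{-1}\zeta)^{\textstyle\cdot}+[\partial_j,\LL\MM^{-1}]\MM\theta .
\]
For (ii) we take $\LL=\nabla\pp^{-1}$, we use $1=\chi(D)+\sum J_j\partial_j$, and we replace $\theta$ by $\tilde\theta$ in the smoothing terms. This gives
\[
E_j=-\nabla\pp^{-1}\MM^{-1}[\partial_j,\MM]\tilde\theta,\qquad V^\flat=\chi(D)\nabla\pp^{-1}\tilde\theta+\sum_jJ_jE_j .
\]
The kernel of $J_j$ is integrable and rapidly decreasing. By the first equation of \eqref{ww},
\begin{equation}\label{integrated}
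\Big|\int_s^t\tilde\theta\Big|_2\lesssim a|t-s|,\qquad\Big|\pp\MM\int_s^t\tilde\theta\Big|_2=\Big|\zeta(t)-\zeta(s)-\int_s^t\GNN\partial_tb\Big|_2\lesssim a .
\end{equation}
Point (iii) is obvious if $|t-s|\le1$. Otherwise we choose $2^k$ comparable to $|t-s|$. Then $\|\int_s^t\tilde\theta\|_{2^k}\lesssim a|t-s|^{1/5}$, and we apply Lemma \ref{weight} and Proposition \ref{dimtwo}.

For (iv), let $q=-\partial_x^{-1}\pp\MM\tilde\theta$ be the flux, and let $q^\flat=\chi(D)q$. By \eqref{integrated}, $Q=\int_s^tq$ satisfies $|Q|_2\lesssim a|t-s|$ and $|Q'|_2\lesssim a$. Hence $|Q|_\infty\lesssim a|t-s|^{1/2}$, and the first two bounds follow. With the notations of Proposition \ref{dimone}, $E_1=K_1q$ and $V^\flat=K_0q$, where $K_1=[\partial_x,\tilde G]$ and $K_0=\chi(D)\tilde G+J_1K_1$. Moreover $K_11=v_*'$ and $K_01=v_*$. The function $K_iQ-(K_i1)\chi(D)Q$ does not change when a constant is added to $Q$. To bound its derivatives at a point $x$, we may therefore assume $Q(x)=0$, and Proposition \ref{dimone} gives the last two bounds.
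\end{proof}

We now smooth the coefficients. If $\chi_1\in C_c^\infty$ is constant near $0$, we put
\[
y^{\chi_1}(x,\xi)=\chi_1\big(\jxi^{-15/16}D_x\big)y,\qquad y^\sharp=y^\chi .
\]
For $e(x)\in S_0(\rho^k)$ we have $e^{\chi_1}\in S(\rho^k)$, and if $k\geq 0$ then $e^{\chi_1}-\chi_1(0)e$ is of order $-\infty$.

\begin{definition}
We denote by $\WW^m$ the set of symbols $\qq(t,x,\xi)\in S_0(\jxi^m)$ such that $\nabla_x\qq\in S_0(\rho^{1/2}\jxi^m)$ and $\partial_t\qq\in S_0(a\jxi^m)$. A \emph{monomial of level} $j\in\mathbb N$ is a symbol $\qq\,y^{\chi_1}$ with amplitude $\qq\in\WW^{-j/2}$ and $y\in\YY^{(3+j)/2}$. It is \emph{oscillating} if $y=\dot y'$ with $y'\in\YY^{1+j/2}$. It is \emph{differentiated} if $y=\partial_iy'$ with $y'\in\YY^{(1+j)/2}$.
\end{definition}

A $\xi$-derivative of $y^{\chi_1}$ is a symbol of the same form, with a cutoff vanishing near $0$, times a function of $\xi$ of order $-1$. For $y\in\YY^k$, \eqref{ysize} gives
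\begin{equation}\label{sharpsize}
y^{\chi_1}\in S\big(\cc\jxi^{\frac{15}{16}(k-2)_+}\big),\qquad(\partial_ty-\dot y)^{\chi_1}\in S\big(\cc^2\jxi^{\frac{15}{16}(k-1)_+}\big).
\end{equation}
In particular, a monomial of level $j$ belongs to $S(\cc\jxi^{-j/32})$.

\subsection{Quasilinearization}

We fix an integer $L\ge8N/\delta$. We write $\equiv$ for equality modulo $O_{H^N}(\cc^2\nn)+O_{H^{N+L}}(\nn)$. Let
\begin{equation}\label{ell}
\ell=\sqrt{(1+|\nabla\zeta|^2)|\xi|^2-(\nabla\zeta\cdot\xi)^2},\qquad u=T_{\sqrt\rt}\zeta+iT_{\sqrt\ell}\,\omega .
\end{equation}
We call \emph{admissible} a finite sum, with amplitudes depending only on $\xi$, of oscillating monomials, of differentiated monomials of level at least $1$, and of monomials $\qq(\xi)\cdot(\partial_jV_1)^\sharp$ of level $0$.

\begin{prop}\label{quasi}
There exists $u_1=u+O_{H^N}(\cc\nn)$ such that
\[
\partial_tu_1+\Op(i\Lambda+ip+\sigma)u_1\equiv0 .
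\]
Here $\sigma$ is admissible, and $p=p_1+p_2$ is real, with $p_1=V_1^\sharp\cdot\xi+\frac12\rt_1^\sharp\Lambda$ and $p_2,\nabla_xp_2\in S(\cc^2\jxi)$.
\end{prop}

\begin{proof}
We proceed in five steps.
\step{a) Paralinearization}
Let $f_1=\partial_t\zeta+T_V\cdot\nabla\zeta-T_\ell\omega$. We use Proposition \ref{para} with $\iota=\min(1,\cc/\nn)$ and expand in $\zeta$, with $b$ fixed. The part of $f_1$ due to $\partial_tb$ is $O_{H^N}(f/\iota)$. By Cauchy's inequality, the terms of degree at least two in $\zeta$ are $O_{H^N}(\cc^3/\iota)$. Both are $\equiv0$. Put $G_b=G[0,b]$. By Proposition \ref{rest}, $(G_b-|D|)\psi=O_{H^\infty}(a)$, so the term of degree zero is $\equiv0$. The term of degree one is $O_{H^N}(\cc\nn)$, and by \eqref{shape} it is
\[
-G_b(\zeta G_b\psi)-\nabla\cdot(\zeta\nabla\psi)+T_{\nabla\psi}\cdot\nabla\zeta+T_{|\xi|}T_{G_b\psi}\zeta .
\]
Bony's decomposition then gives
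\[
f_1\equiv-T_{\nabla\cdot V_1}\zeta-\Xi\psi-|D|\RR(\zeta,|D|\psi)-\nabla\cdot\RR(\zeta,\nabla\psi),\qquad\Xi:=|D|T_\zeta|D|+\nabla\cdot T_\zeta\nabla .
\]
If $k$ is the frequency of $\zeta$, the symbol of $\Xi$ is the paraproduct cutoff times $|\xi+k||\xi|-(\xi+k)\cdot\xi$, which vanishes to second order at $k=0$. So $\Xi$ is of order $0$ with norm $O(\cc)$, and $\Xi\psi\equiv\Xi\omega$.

For the second equation we use \eqref{K}, $\nabla\psi=V+w\nabla\zeta$, $\partial_t\zeta=w-V\cdot\nabla\zeta$, and the fact that $V,w,\nabla\zeta$ are $O_{W^{2,\infty}}(\cc)$ and $O_{H^{N-1}}(\nn)$. Put $\RR_0=\frac12\RR(V,V)-\frac12\RR(w,w)$. Modulo $O_{H^{N+1}}(\cc^2\nn)$,
\begin{align*}
\KK-\RR_0&=T_{V+w\nabla\zeta}\cdot V+T_{V\cdot\nabla\zeta-w}w+T_{wV}\cdot\nabla\zeta
=T_V\cdot\nabla\psi-T_w\partial_t\zeta-T_{wV}\cdot\nabla\zeta\\
&=T_V\cdot\nabla\omega+T_{V\cdot\nabla w}\zeta-T_w\partial_t\zeta .
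\end{align*}
Hence $\partial_t\omega+T_V\cdot\nabla\omega+T_\rt\zeta=-P-\RR_0$, modulo $O_{H^{N+1}}(\cc^2\nn)+O_{H^\infty}(\nn)$. By Proposition \ref{tame}, we may replace $(V,w)$ by $(\nabla\psi,|D|\psi)$ in $\RR_0$, with errors of the same kind.

\step{b) Symmetrization}
We apply $T_{\sqrt\rt}$ to the first equation and $iT_{\sqrt\ell}$ to the second one. In the seminorms of Lipschitz symbols, $\ell=|\xi|+O(\cc^2)$ and $\sqrt\rt=1+\frac12\rt_1+O(\cc^2)$. In those of bounded symbols, $\partial_t\sqrt\ell=O(\cc^2)$ and $\partial_t\sqrt\rt=\frac12\dot\rt_1+O(\cc^2)$. The remainders $T_eT_{e'}-T_{ee'}$ are bilinear in $(e,e')$, so only the parts linear in $\rt_1$ or $V_1$ have to be kept. We obtain
\begin{equation}\label{sym}
\begin{aligned}
\partial_tu+T_V\cdot\nabla u+iT_{\sqrt{\rt\ell}}u\equiv{}&\tfrac12T_{\dot\rt_1}\zeta-\tfrac i2[\Lambda,T_{\rt_1}]\zeta-T_{\nabla\cdot V_1}\zeta+i[T_{V_1}\cdot\nabla,\Lambda]\omega-\Xi\omega\\
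&-|D|\RR(\zeta,|D|\psi)-\nabla\cdot\RR(\zeta,\nabla\psi)-i\Lambda\RR_0 .
\end{aligned}
\end{equation}
In the first five terms on the right, we may replace the high frequency factors $\zeta$ and $\omega$ by $\re u$ and $\Lambda^{-1}\im u$.

\step{c) Symbol smoothing}
Consider a bilinear Fourier multiplier with input frequencies $k,\xi$, and let $K_-\le K_+$ be their lengths. We call it \emph{balanced} if the following holds. Its symbol is supported where $|k|,|\xi|,|k+\xi|\ge1$ and $K_-\gtrsim K_+^{15/16}$. On each dyadic block of $(k,\xi,k+\xi)$ it is $O(K_+K_-^{1/2})$. Finally, if we take as coordinates the smallest of these three frequencies and one of the others, each derivative gains the inverse of the size of its coordinate. Each block then has an integrable kernel, and maps $L^\infty\times L^2$ and $L^2\times L^\infty$ to $L^2$ with norm $O(K_+K_-^{1/2})$. The second line of \eqref{sym} is $\equiv$ to a sum of balanced terms in $Z_\pm$.

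Next we consider the five terms above, and also $T_{V_1}\cdot\nabla u$ and $\frac i2T_{\rt_1}\Lambda u$. We split their symbols by means of $\chi(\jxi^{-15/16}k)$, where $k$ is the frequency of the coefficient.

In the part with $1-\chi$, the smoothing component of the coefficient gives $O_{H^\infty}(\nn)$, and so do the bounded frequencies. The rest is balanced. In it we may replace $u$ by $Z_+$, because $u-Z_+=O_{H^{N-1/2}}(\cc\nn)$ at high frequencies and $K_+^{3/2}K_-^{1/2}\lesssim K_-^{21/10}$, with $21/10<11/4$.

In the part with $\chi$ we use Taylor's formula at $k=0$. Since $|k|/|\xi|\lesssim\jxi^{-1/16}$, a remainder of high order is $O_{H^{N+L}}(\nn)$. The Taylor terms give $ip_1$ and monomials. The term $T_{\dot\rt_1}$ gives an oscillating monomial. The terms with $V_1$ give $\partial^\alpha V_1$, $|\alpha|\ge1$, at level $2|\alpha|-2$. The commutator with $T_{\rt_1}$ gives $\partial^\alpha\rt_1$, $|\alpha|\ge1$, at level $2|\alpha|-1$. The operator $\Xi$ gives $\partial^\alpha\zeta$, $|\alpha|\ge2$, at level $2|\alpha|-3$. Their sum is admissible.

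There remain the symbols $e=(V-V_1)\cdot\xi$ and $e=(1-\chi(\xi))(\sqrt{\rt\ell}-\Lambda-\frac12\rt_1\Lambda)$. They are $O(\cc^2)$, of orders $1$ and $1/2$, with regularity $W^{2,\infty}$ and $W^{1,\infty}$ in $x$. So $e-e^\sharp$ is a bounded symbol of order $0$ and size $\cc^2$, and $T_eu\equiv T_{e^\sharp}u\equiv\Op(e^\sharp)u$. We let $p_2$ be the sum of these two symbols $e^\sharp$. We have obtained
\[
\partial_tu+\Op(i\Lambda+ip+\sigma)u+\Op(\sigma')\bar u\equiv\sum\mathcal B(Z_\pm,Z_\pm),
\]
with $\sigma,\sigma'$ admissible and each $\mathcal B$ balanced.

\step{d) The balanced terms}
If $0<A_1\le A_2\le A_3\le A_1+A_2$, then $\sqrt{A_1}+\sqrt{A_2}-\sqrt{A_3}\ge\frac12\sqrt{A_1}$. Hence the phases $\phi=|k+\xi|^{1/2}\mp|k|^{1/2}\mp|\xi|^{1/2}$ satisfy $|\phi|\ge\frac12\min(|k|,|\xi|,|k+\xi|)^{1/2}$. Their derivatives on a block, divided by $|\phi|$, obey the rule stated in c). Let $\tilde{\mathcal B}$ be obtained by dividing the symbol of $\mathcal B$ by $i\phi$. For $n\ge1$, its blocks map $L^\infty\times L^2$ and $L^2\times L^\infty$ to $H^n$ with norm $O(K_+^{n+1})$. We put the factor of lower frequency in $L^\infty$ and use
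\[
K_+^{5/2}\lesssim K_-^{8/3},\quad\tfrac83<\tfrac{11}4,\qquad K_+^{3/2}\lesssim K_-^{8/5},\quad\tfrac85<\tfrac74 .
\]
Since $Z_\pm$ is $O_{C^{11/4}}(\cc)$ and $O_{H^{N-1/2}}(\nn)$, we get $\tilde{\mathcal B}(Z_\pm,Z_\pm)=O_{H^{N+1}}(\cc\nn)$. By \eqref{Nbound}, $\tilde{\mathcal B}(Z_\pm,\NN)$ and $\tilde{\mathcal B}(\NN,Z_\pm)$ are $O_{H^N}(\cc^2\nn)$. An argument $O_{H^\infty}(a)$ gives $O_{H^\infty}(\nn)$. In view of \eqref{Z}, replacing $u$ by $u-\sum\tilde{\mathcal B}(Z_\pm,Z_\pm)$ removes the right-hand side.

\step{e) The terms in $\bar u$}
Assume that $\sigma'$ is a sum of monomials of level at least $j$, with amplitudes depending only on $\xi$. Let $n=\sigma'/(2i\Lambda)$. By \eqref{sharpsize}, $n\in S(\cc\jxi^{-1/2})$ and $\nabla_xn\in S(\cc)$. We replace $u$ by $u+\Op(n)\bar u$. The operator $\Op(iV^\sharp\cdot\xi)$ is real, so it produces its commutator with $\Op(n)$, whose symbol is in $S(\cc^2)$ by \eqref{comm}. The rest of $p$, and $\sigma,\sigma'$, are in $S(\cc\jxi^{1/2})$, so they also produce symbols in $S(\cc^2)$. Hence $\sigma'$ is replaced by $-\partial_tn-i(\Lambda\#n-n\Lambda)$. Modulo $S(\cc^2)+S(\jxi^{-L})$, this is a sum of monomials of level at least $j+1$. After $32L$ steps, $\Op(\sigma')\bar u\equiv0$.
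\end{proof}

\subsection{The modified energy}\label{s:energy}

The physical energy takes care of the frequencies below $\lambda_0:=a^{-2/L}$. We discard them with the weight
\[
\varpi(\xi)=\jxi^{N+L}(\lambda_0+\jxi)^{-L}\le\min\big(\jxi^N,a^2\jxi^{N+L}\big),\qquad v=\varpi(D)u_1 .
\]
We have $|\partial^\alpha\varpi|\lesssim\varpi\jxi^{-|\alpha|}$ uniformly in $a$. Conjugation by $\varpi(D)$ only adds admissible terms to $\sigma$, modulo $S(\cc^2)+S(\jxi^{-L})$. So, with a new admissible $\sigma$,
\begin{equation}\label{v}
\partial_tv+\Op(i\Lambda+ip+\sigma)v=O_{L^2}(\cc^2\nn),\qquad|v|_2\lesssim\nn,\qquad|v|_{H^{-L}}\lesssim a^2\nn .
\end{equation}
Furthermore $\nn\lesssim a+|u_1|_{H^N}\lesssim|v|_2+\lambda_0^N(a+\cc\nn)$ and $\lambda_0^N\le a^{-\delta/4}$. Hence
\begin{equation}\label{recover}
\nn\lesssim|v|_2+a^{1-\delta/4}.
\end{equation}

\begin{prop}\label{energy}
There is a constant $\kappa\in(0,1)$ such that, with $T_*=\kappa a^{-2}$ and for $0\le t_0\le t\le\min(T',t_0+T_*)$,
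\[
|v(t)|_2^2\lesssim|v(t_0)|_2^2+\int_{t_0}^t(\cc^2+T_*^{-1})\nn^2 .
\]
\end{prop}

\begin{proof}
To justify the computations, we multiply $\varpi$ by $\langle\iota\xi\rangle^{-1}$ and let $\iota\to0$ at the end. The bounds \eqref{v} and all the constants below are uniform in $\iota$, and also in $\kappa$ for $a^2\le\kappa\ll1$. We look for an energy $\mathcal F=\re(\Op(m)v,v)$ with $m\in S(1)$. By \eqref{v},
\begin{gather*}
\frac{d\mathcal F}{dt}=\re(\Op(\DD m)v,v)+O(\cc^2\nn^2),\\
\DD m:=\partial_tm+i(\Lambda\#m-m\Lambda)+i(p^*\#m-m\#p)-m\#\sigma-\sigma^*\#m .
\end{gather*}
Let $\nu=\jxi^{-1/2}+T_*^{-1}$. We call \emph{harmless} the symbols of
\[
S(\cc^2)+S(\cc\rho^{1/2}\nu^{1/2})+S(\jxi^{-L}).
\]
By Proposition \ref{coefficients} (i),
\begin{equation}\label{trade}
\text{a differentiated monomial of level $j\ge1$ is oscillating of level $j$, up to a harmless symbol.}
\end{equation}

\step{a) The Morawetz weight}
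The function $\varphi_0=\langle x\rangle-\log(1+\langle x\rangle)$ satisfies $|\nabla\varphi_0|\le1$, $c\langle x\rangle^{-2}\le\nabla^2\varphi_0\le C\langle x\rangle^{-1}$, and $|\partial^\alpha\varphi_0|\lesssim\langle x\rangle^{-2}$ for $|\alpha|\ge3$. We put
\[
m_0=C_0-(\nabla\varphi_0*\mathsf w)\cdot\xi/\jxi,\qquad\mathsf A=\nabla^2\varphi_0*\mathsf w\ge c\rho,
\]
with $C_0$ so large that $\re\Op(m_0)\ge2$. By the Cauchy-Schwarz inequality, $\mathsf A\in S_0(\rho^{1/2})$, so $m_0\in\WW^0$. Also $\nabla\mathsf A\in S_0(\rho)$. Let $\varkappa(\xi)$ be smooth, real, and equal to $\xi(2|\xi|^{3/2}\jxi)^{-1/2}$ for $|\xi|\ge1$. Then
\[
i(\Lambda\#m_0-m_0\Lambda)=-\sum_{j,k}\varkappa_j\#\mathsf A_{jk}\#\varkappa_k\qquad\text{modulo }S(\rho\jxi^{-3/2})+S(\jxi^{-L}).
\]
Let $\mathcal J=|\rho^{1/2}\varkappa(D)v|_2$. We write $1=\chi+\tilde\varkappa\cdot\varkappa$ with $\tilde\varkappa$ of order $1/4$, that is, $v=\chi(D)v+\tilde\varkappa(D)\rho^{-1/2}\cdot\rho^{1/2}\varkappa(D)v$. The symbolic calculus then gives
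\begin{align*}
|\Op(e)v|_2&\lesssim\mathcal J+|v|_{H^{-L}}&&\text{for }e\in S(\rho^{1/2}\jxi^{-1/4}),\\
|(\Op(e)v,v)|&\lesssim\mathcal J^2+|v|_2|v|_{H^{-L}}&&\text{for }e\in S(\rho\jxi^{-1/2}).
\end{align*}
A symbol of $S(\rho\jxi^{-3/2})$ is the sum of an arbitrarily small symbol of $S(\rho\jxi^{-1/2})$ and of a symbol with bounded support in $\xi$. Since $\nu^{1/2}$ is comparable to $\jxi^{-1/4}+T_*^{-1/2}$, we conclude that for every harmless $e$,
\begin{equation}\label{morawetz}
\begin{aligned}
\re\big(\Op(i(\Lambda\#m_0-m_0\Lambda)+e)v,v\big)&\le-c\mathcal J^2+C\cc\mathcal J\nn+C(\cc^2+\cc T_*^{-1/2})\nn^2\\
&\le C(\cc^2+T_*^{-1})\nn^2 .
\end{aligned}
\end{equation}

\step{b) The structure of $\DD m$}
Let $m\in\WW^0$. By \eqref{comm}, $p_2$ contributes to $\DD m$ a symbol of $S(\cc^2)$. We expand the terms containing $p_1$ and $\sigma$ down to the order $-L$. The products $p_1m$ cancel. Put $\mathsf v=V_1^\sharp\cdot\xi$, and let $\sigma_0$ be the sum of the terms $\qq(\xi)\cdot(\partial_jV_1)^\sharp$ of $\sigma$. We first find
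\begin{equation}\label{orderzero}
\nabla_\xi\mathsf v\cdot\nabla_xm-\nabla_x\mathsf v\cdot\nabla_\xi m+(\nabla_x\cdot\nabla_\xi\mathsf v-2\re\sigma_0)m .
\end{equation}
Every other term is oscillating, or is differentiated of level at least $1$, or contains an $x$-derivative of $m$ and lies in $S(\cc\rho^{1/2}\jxi^{-1/2})$. We use \eqref{trade}, and we insert Proposition \ref{coefficients} (ii) in \eqref{orderzero}. This gives
\begin{equation}\label{structure}
\DD m=(\partial_t+\XX)m+i(\Lambda\#m-m\Lambda)+\text{oscillating monomials}+\text{harmless symbols},
\end{equation}
where, for some symbols $\mathbf s_j(\xi)\in S_0(1)$ independent of $m$,
\[
\XX=V^\flat\cdot\nabla_x-\sum_j(E_j\cdot\xi)\partial_{\xi_j}+\sum_j\mathbf s_j(\xi)\cdot E_j .
\]

\step{c) The slow current}
We construct a symbol $n$ on the interval under study such that
\begin{equation}\label{slow}
n\in S_0(a\rho^{1/2}\nu^{-1/2}),\quad\partial_tn\in S_0(a),\quad(\partial_t+\XX)(m_0+n)\in S_0(a\rho^{1/2}\nu^{1/2})+S_0(a^2).
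\end{equation}
Note that $a\nu^{-1/2}\le\kappa^{1/2}$ and $\nu\le2$.

\medskip\noindent$\star$ The case $d=2$. For a symbol $e$ and a rate $\nu'$, put
\[
\mathcal I_{\nu'}e(t)=-\int_{t_0}^te^{-\nu'(t-s)}e(s)\,ds=-e^{-\nu'(t-t_0)}\int_{t_0}^te-\int_{t_0}^t\nu'e^{-\nu'(t-s)}\Big(\int_s^te\Big)ds,
\]
so that $(\partial_t+\nu')\mathcal I_{\nu'}e=-e$. By Proposition \ref{coefficients}, $e_0=\XX m_0$ is in $S_0(a\rho^{1/2})$ and $\int_s^te_0\in S_0(a\rho^{1/2}|t-s|^{1/4})$. Let $n_0=\mathcal I_\nu e_0$. Since $|\partial_\xi^\alpha e^{-\nu\tau}|\lesssim\jxi^{-|\alpha|}e^{-\nu\tau/2}$, we get
\[
n_0\in S_0(a\rho^{1/2}\nu^{-1/4})\subset S_0(a^{1/2}\rho^{1/2}),\qquad n_0(t)-n_0(s)\in S_0(a\rho^{1/2}|t-s|^{1/4}).
\]
The second bound follows from the first one where $\nu|t-s|\ge1$, and from the equation of $n_0$ elsewhere. Now $e_1=\XX n_0\in S_0(a^{3/2}\rho^{1/2})$. We estimate $\int_s^te_1$ as for a Young integral. We bisect $[s,t]$ until the intervals have length at most $1$, and on each interval we freeze $n_0$ at the left endpoint. The first approximation is $(\int_s^t\XX)n_0(s)$. Bisecting the intervals of length $\tau$ changes it by $|t-s|/\tau$ terms of $S_0(a^2\tau^{1/2}\rho^{1/2})$. The last approximation has an error in $S_0(a^2|t-s|\rho^{1/2})$. Summing over the dyadic values $\tau\ge1$,
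\[
\int_s^te_1\in S_0\big((a^{3/2}|t-s|^{1/4}+a^2|t-s|)\rho^{1/2}\big).
\]
So $n_1=\mathcal I_ae_1\in S_0(a\rho^{1/2})$. With $n=n_0+n_1$ we have $(\partial_t+\XX)(m_0+n)=-\nu n_0-an_1+\XX n_1$, and \eqref{slow} holds.

\medskip\noindent$\star$ The case $d=1$. Here the current is too strong for a finite iteration. But it is driven by a single scalar function, so we can integrate it exactly, as in \cite{Su}. We write
\[
\XX=q^\flat\XX_*+\XX',\qquad\XX_*=v_*\partial_x-v_*'\xi\partial_\xi+\mathbf s_1v_*' .
\]
Let $\Phi_\tau$ be the flow of the vector field $(v_*,-v_*'\xi)$, which is the cotangent lift of the flow of $v_*$. For $|\tau|\le1$ it moves $x$ by $O(1)$ and multiplies $\xi$ by a factor comparable to $1$. So the composition with $\Phi_\tau$ and the group $e^{-\tau\XX_*}$ are bounded on our classes $S_0$. We freeze the space variable of $q^\flat$ at a point $x'$, and we solve
\[
\partial_t\tilde n+q^\flat(t,x')\XX_*(m_0+\tilde n)=-\nu\tilde n,\qquad\tilde n(t_0)=0 .
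\]
For fixed $t$, put $Q(s)=\int_s^tq^\flat(\cdot,x')$. Then $|Q|\le1$ if $\kappa$ is small. Put also
\[
I(s)=e^{-Q(s)\XX_*}m_0-m_0,\qquad\Gamma(s)=\int_s^t\nu\circ\Phi_{-Q(s')}\,ds'\ge c\nu(t-s).
\]
The method of characteristics and an integration by parts give
\[
\tilde n(t)=-\int_{t_0}^te^{-\Gamma}\partial_sI\,ds=e^{-\Gamma(t_0)}I(t_0)+\int_{t_0}^t(\nu\circ\Phi_{-Q(s)})e^{-\Gamma(s)}I(s)\,ds .
\]
Since $\XX_*m_0\in S_0(\rho^{1/2})$, Proposition \ref{coefficients} (iv) shows that $I\in S_0(a|t-s|^{1/2}\rho^{1/2})$ and $\Gamma\in S_0(\nu|t-s|)$. For $k\ge1$ it gives $\partial_{x'}^kQ=O(a)$, hence $\partial_{x'}^kI\in S_0(a\rho^{1/2})$ and $\partial_{x'}^k\Gamma\in S_0(a\nu|t-s|)$. Therefore
\[
\tilde n\in S_0(a\rho^{1/2}\nu^{-1/2}),\qquad\partial_{x'}^k\tilde n\in S_0(a\rho^{1/2})\quad(k\ge1).
\]
By the equation, $\partial_t\tilde n$ and its $x'$-derivatives are in $S_0(a)$. Let $n_0$ be the restriction of $\tilde n$ to $x'=x$. Then $m_0+n_0\in\WW^0$, and $(\partial_t+q^\flat\XX_*)(m_0+n_0)+\nu n_0=q^\flat v_*\partial_{x'}\tilde n|_{x'=x}\in S_0(a^2)$. Finally we put $n_1=-(\int_{t_0}^t\XX')(m_0+n_0(t))$. By Proposition \ref{coefficients} (iv), $n_1\in S_0(a\rho^{1/2})$ and $(\partial_t+\XX)n_1+\XX'(m_0+n_0)\in S_0(a^2)$. So $n=n_0+n_1$ satisfies \eqref{slow}.

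\step{d) The oscillating terms}
By \eqref{slow}, $m_0+n\in\WW^0$, and $\Lambda\#n-n\Lambda\in S(a\rho^{1/2}\nu^{-1/2}\jxi^{-1/2})$ is harmless. Hence \eqref{structure} shows that $\DD(m_0+n)-i(\Lambda\#m_0-m_0\Lambda)$ is a finite sum of oscillating monomials, plus a harmless symbol.

Let $\qq\,\dot y^{\chi_1}$ be one of these monomials, of level $j$, and let $n'=-\qq\,y^{\chi_1}$. By \eqref{sharpsize}, $n'$ and $\nabla_xn'$ are in $S(\cc)$, and $\partial_tn'+\qq\,\dot y^{\chi_1}\in S(\cc^2)$. By \eqref{comm}, the terms of $\DD n'$ containing $p$ or $\sigma$ are in $S(\cc^2)$. Modulo $S(\jxi^{-L})$, $\Lambda\#n'-n'\Lambda$ is a combination of terms $\partial_\xi^\alpha\Lambda\,\partial_x^\alpha(\qq\,y^{\chi_1})$ with $\alpha\ne0$. If all the derivatives fall on $\qq$, we get a symbol of $S(\cc\rho^{1/2}\jxi^{-1/2})$, which is harmless. Otherwise we get a differentiated monomial of level at least $j+1$, and \eqref{trade} applies. So adding $n'$ replaces our monomial by oscillating monomials of higher level. Those of level at least $32L$ are harmless.

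After finitely many steps we have a symbol $m$ such that $m-m_0\in S(\kappa^{1/2}+\cc)$ and $\DD m-i(\Lambda\#m_0-m_0\Lambda)$ is harmless. For $\kappa$ and $a$ small, $\mathcal F$ is comparable to $|v|_2^2$, and \eqref{morawetz} gives the result.
\end{proof}

\subsection{Large time existence}

\begin{proof}[Proof of Theorem \ref{mainphys}]
By Lemma \ref{norms}, $\|U^0\|+|\nabla\psi^0|_{H^{N-1}}\lesssim a$. The depth and $\rt$ are thus initially bounded from below, and there is a local solution. The left-hand side of \eqref{boot} is continuous in time, by interpolation. Suppose that \eqref{boot} holds on $[0,T']$ with $T'\le T$, and let $\mathsf y=|v|_2+a^{1-\delta/4}$. By \eqref{recover}, Propositions \ref{average} and \ref{energy} and Gronwall's lemma, $\mathsf y$ grows at most by a fixed factor $C_1$ on each interval of length $T_*$. We need at most $1+(c/\kappa)\log(1/a)$ such intervals. We choose $c$ so that $(c/\kappa)\log C_1\le\delta/4$. Then $\nn\lesssim a^{1-\delta/2}$ on $[0,T']$. For $a$ small, Lemma \ref{norms} shows that \eqref{boot} holds with $\bar a/2$ and that $\E(U)^{1/2}\le a^{1-\delta}$. Moreover the depth is at least $1/(2M)$, and $\rt\ge1/2$ by \eqref{abound}. So the local theorem extends the solution by a time independent of $T'$, and a continuity argument ends the proof.
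\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathsf g=\epsilon\mu^{-(d+1)/4}\le1$ and $\mathsf L=\log(1/\epsilon)$, so that $\Theta=\mathsf L\mathsf g^{-2}$. After the scaling \eqref{scaling}, \eqref{H} holds with $M$ independent of the parameters, because $d\le2$. The energy becomes $\mu^{1/2}\mathsf g^2\E_\mu(U)$, and $f\lesssim\mu^{3/4}\mathsf gF$. We take
\[
a=C_2\mu^{1/4}\max\big(\mathsf g,(\mathsf gF\mathsf L)^{1/3}\big).
\]
For $C_2$ large and $\epsilon$ small, $\epsilon\le a\le\epsilon^{1/4}$, and Theorem \ref{mainphys}, with $\delta/2$ in place of $\delta$, applies with the time $\frac c4a^{-2}\mathsf L$. Multiplying this time by $\sqrt\mu$ gives $T$. Finally $\E_\mu(U)^{1/2}\le\epsilon^{-\delta/2}C_2\max(1,(F\Theta)^{1/3})\lesssim\epsilon^{-\delta/2}(1+FT)$.
\end{proof}

\section{Amplification by wave blocking}\label{s:blocking}

In this part we prove Theorem \ref{sharp}. An adverse current can stop a group of short waves. This is known as wave blocking (see \cite{Pe}). We use the forcing to create a weak current, and we tune it so that a wave packet stays at a point where the topography makes the current converge. The wavelength of the packet then keeps decreasing. For a transfer of energy to high frequencies in the presence of constant vorticity, see \cite{LMMT}.

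We put $R=a^{-2}$ and $\tau=t/R$. The constants $C$ that appear as exponents of $K$ depend only on $b_0$. We choose $\kappa_0$ so small that all these powers satisfy $K^C\le R^{1/4}$.

\subsection{A current under a flat surface}

Let $\Psi_*$ and $v_*$ be as in Proposition \ref{dimone}. By Hopf's lemma, $v_*>0$. If $v_*$ were constant, unique continuation would give $\Psi_*=1+v_*z$, and the bottom would be flat. Changing $x$ into $-x$ if needed, we can fix a nontrivial compact interval $I_0$ on which $v_*'<0$.

For $s\in\R$, let $b_s=b_0+s\,\partial_x[\chi(x/R)]$. Let $\Psi_s\in H^1$ be harmonic in $\{-1+b_s<z<0\}$, equal to $0$ at the top and to $-\chi(x/R)$ at the bottom. We put $\mathsf u(s,x)=\partial_z\Psi_s(x,0)$. The proof of Proposition \ref{laplace} applies to this Dirichlet problem. It shows that $s\mapsto\mathsf u(s,\cdot)\in H^k$ is holomorphic and $O(R^{1/2})$ for $|s|<cR$. Hence
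\begin{equation}\label{us}
|\partial_s^j\mathsf u|_{H^k}\lesssim R^{1/2-j}\qquad\text{for }|s|\le R^{1/4}.
\end{equation}
By the maximum principle \eqref{barrier} and odd reflection, $\mathsf u(0,\cdot)$ is bounded in every $W^{k,\infty}$ and tends to $v_*$ in $C^1_{\rm loc}$ as $R\to\infty$. So for $|s|\le R^{1/4}$ and $R$ large, $\mathsf u$ and all its derivatives are bounded, and $\mathsf u\ge c$, $-\partial_x\mathsf u\ge c$ on $I_0$.

For any smooth function $s(\tau)$ we set
\[
b=b_{s(\tau)},\qquad W(\tau,x)=s'(\tau)\mathsf u(s(\tau),x),\qquad\partial_x\bar\psi=\bar V=R^{-1}W,\qquad P=-\partial_t\bar\psi-\tfrac12\bar V^2 .
\]
The velocity $R^{-1}s'(\partial_z\Psi_s,-\partial_x\Psi_s)$ satisfies both kinematic conditions, so $(0,\bar\psi)$ solves \eqref{ww}.

Let $\vartheta(\tau)\in[0,1]$ be smooth, equal to $0$ near $\tau=0$ and to $1$ for $\tau\ge\min(1,|I_0|)$. We define $s$, a position $X$ and a frequency $\xi$ by
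\begin{equation}\label{control}
s'=\frac{\vartheta}{2\sqrt\xi\,\mathsf u(s,X)},\qquad X'=\frac{\vartheta-1}{2\sqrt\xi},\qquad\xi'=-s'\partial_x\mathsf u(s,X)\,\xi,
\end{equation}
with $s(0)=0$, $X(0)=\max I_0$ and $\xi(0)=1$. Then $X$ stays in $I_0$, and $(\sqrt\xi)'=-\vartheta\partial_x\mathsf u/(4\mathsf u)$. So for $0\le\tau\le K+1$,
\begin{equation}\label{growth}
c(1+\tau)\le\sqrt\xi\le C(1+\tau),\qquad0\le s'\le\frac C{1+\tau},\qquad s\le C\log K,
\end{equation}
and all the derivatives of $s$ are bounded. We switch $s'$ off smoothly on $[K,K+1]$. By \eqref{us}, $f\lesssim R^{-3/2}=a^3$. The current vanishes at $t=0$.

\subsection{Linear amplification}

By \eqref{shape}, the linearization of \eqref{ww} at $(0,\bar\psi)$ is
\begin{equation}\label{lin}
\partial_t\eta+\partial_x(\bar V\eta)-G[0,b]\varphi=0,\qquad\partial_t\varphi+\bar V\partial_x\varphi+\eta=0 .
\end{equation}
Let $\phi$ be the harmonic extension of $\varphi$, and let $\vartheta_1(z)$ be the cutoff of Appendix \ref{a:laplace}. Then
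\[
(G[0,b]\varphi,\bar V\partial_x\varphi)=\int\nabla_{x,z}\phi\cdot\nabla_{x,z}(\vartheta_1\bar V\partial_x\phi)=O(|\bar V|_{W^{1,\infty}}|\pp\varphi|_2^2)
\]
after an integration by parts. So the energy $|\eta|_2^2+(G[0,b]\varphi,\varphi)$ grows at a rate $O(s'/R)$. By \eqref{growth}, the propagator of \eqref{lin} is bounded by $K^C$ on $[0,KR]$, for the norm $|(\eta,\pp\varphi)|_2$.

We construct a Gaussian beam (see \cite{Ra}). By \eqref{control}, $(X,\xi)$ is a trajectory of the Hamiltonian $\mathsf H=W\xi-\sqrt\xi$. Let $(y_1,y_2)$ solve the linearized equations along it,
\[
y_1'=W_xy_1+\tfrac14\xi^{-3/2}y_2,\qquad y_2'=-W_{xx}\xi y_1-W_xy_2,\qquad(y_1,y_2)(0)=(1,i).
\]
The system satisfied by $(y_1,y_2/\xi)$ has coefficients $O(1/(1+\tau))$, and $\im(y_2\bar y_1)=1$. So $K^{-C}\le|y_1|\le K^C$, and $\Gamma=y_2/y_1$ satisfies $|\Gamma|\le K^C$ and $\im\Gamma=|y_1|^{-2}$. With $y=x-X(\tau)$ and $\mathsf D=\partial_\tau+W\partial_x$, we put
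\[
\mathsf S=\int_0^\tau(\xi X'-\mathsf H)+\xi y+\tfrac12\Gamma y^2,\qquad A=y_1^{-1/2}\xi^{-1/4},\qquad\varphi=Ae^{iR^2\mathsf S},\qquad\eta=-R^{-1}\mathsf D\varphi .
\]
The second equation of \eqref{lin} holds exactly. We have $|\varphi|_2^2=\sqrt\pi R^{-1}\xi^{-1/2}$ and $|y^k\varphi|_2\le K^CR^{-k-1/2}$ for $k\le4$. The Fourier transform of $\varphi$ is a Gaussian centered at $R^2\xi$, of width at most $K^CR$. By Proposition \ref{rest}, $G[0,b]\varphi=-i\partial_x\varphi+O_{L^2}(R^{-2})$. Up to this error, the left-hand side of the first equation is $-e^{iR^2\mathsf S}$ times
\[
R^2A\big(\mathsf S_x-(\mathsf{DS})^2\big)+i\big(2A'\mathsf{DS}+A\mathsf D^2\mathsf S+AW_x\mathsf{DS}\big)+R^{-2}(A''+W_xA').
\]
Hamilton's equations and the Riccati equation of $\Gamma$ give $\mathsf{DS}=\sqrt{\mathsf S_x}+O(y^3)$ near $y=0$. So the first bracket is $O(K^C(|y|^3+|y|^4))$. At $y=0$ the second bracket is
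\[
A\sqrt\xi\,\Big(\frac{2A'}A+\frac{\xi'}{2\xi}+\frac\Gamma{4\xi^{3/2}}+W_x\Big)=0,
\]
so it is $O(K^C|A|(|y|+|y|^2))$. The first equation of \eqref{lin} therefore holds up to $O_{L^2}(K^CR^{-3/2})$. Moreover
\begin{equation}\label{eta}
\eta=-iR\sqrt\xi\,\varphi+O_{L^2}(K^CR^{-1/2}).
\end{equation}

\subsection{Nonlinear amplification}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\varsigma_0=\varsigma R^{-2N}$, $U^{\rm app}=\varsigma_0R^{-1/2}\re(\eta,\varphi)$ and $U^0=U^{\rm app}|_{t=0}$. For $k\ge0$ we have $|(\zeta^0,\pp\psi^0)|_{H^k}\lesssim\varsigma R^{2(k-N)}$. In particular $|w\partial^\alpha\zeta^0|_{H^{1/2}}\lesssim|\nabla\psi^0|_{H^1}|\zeta^0|_{H^{N+1/2}}\lesssim\varsigma$ for $|\alpha|\le N$, and $\E(U^0)^{1/2}\lesssim\varsigma$.

Let $U\in E^N_{KR}$ be a solution. We may assume that $\E(U)$ stays below a small constant, since otherwise there is nothing to prove. By Lemma \ref{norms}, $\mathsf Z=(\zeta,\pp(\psi-\bar\psi))$ is then bounded in $H^{N-1/2}$. As long as $|\mathsf Z|_2\le R^{1/2}\varsigma_0$, a quantity which is at most $R^{-2N}$, interpolation and $N\ge6$ give
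\[
|\mathsf Z|_{H^2}^2\lesssim|\mathsf Z|_2^{14/11}\le R^{-3}|\mathsf Z|_2 .
\]
By Proposition \ref{laplace} with $s=2$, the pair $(\zeta,\psi-\bar\psi)$ solves \eqref{lin} up to an error $O(|\mathsf Z|_{H^2}^2)$ in $H^1\times H^1$. The pair $U^{\rm app}$ solves \eqref{lin} up to $O(K^CR^{-2}\varsigma_0)$ in the energy norm. Hence
\[
|\mathsf Z-(\zeta^{\rm app},\pp\psi^{\rm app})|_2\lesssim K^CR^{-1}\varsigma_0 .
\]
This gives $|\mathsf Z|_2\lesssim K^C\varsigma_0$, so by continuity the estimate holds on $[0,KR]$. By \eqref{eta} and \eqref{growth}, the part of $\zeta(KR)$ with frequencies above $cR^2K^2$ has an $L^2$ norm of at least $c\varsigma_0$. Thus $|\zeta(KR)|_{H^N}\gtrsim K^{2N}\varsigma$.
\end{proof}

\appendix

\section{The Laplace problem}\label{a:laplace}

We assume \eqref{H}. We put $h_*=1/(8M)$, $\Omega_0=\{-h_0<z<0\}$ and $\mathcal S=\R^d\times(-3h_*,0)$. Let $\vartheta_1(z)$ be smooth, equal to $1$ for $z\ge-h_*$ and to $0$ for $z\le-2h_*$. Let $\vartheta_2(z)$ be smooth, equal to $0$ for $z\ge-5h_*$ and to $1$ for $z\le-6h_*$. We map $\Omega_0$ onto the fluid domain by $z\mapsto z+\sigma$, with
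\[
\sigma=\vartheta_1\tilde\zeta+\vartheta_2b_1,\qquad\tilde\zeta=e^{z\langle D\rangle}\zeta\quad\text{or}\quad\tilde\zeta=\zeta .
\]
Write $B$ for $\partial_tb$. The transported potential $\phi$ is equal to $\psi$ on $z=0$, and for all $\phi'\in H^1(\Omega_0)$ vanishing there,
\begin{equation}\label{variational}
\int_{\Omega_0}(1+Q)\nabla_{x,z}\phi\cdot\nabla_{x,z}\phi'=-\int_{\R^d}B\,\phi'|_{z=-h_0},\qquad
Q=\begin{pmatrix}\partial_z\sigma\,I&-\nabla\sigma\\-\nabla\sigma^t&\frac{|\nabla\sigma|^2-\partial_z\sigma}{1+\partial_z\sigma}\end{pmatrix}.
\end{equation}
Moreover $w=\partial_z\phi/(1+\partial_z\sigma)$ on $z=0$. We allow $\zeta$ and $b_1$ to be complex, and $|\nabla\sigma|^2$ then means $\nabla\sigma\cdot\nabla\sigma$. For $0<\iota\le1$ we define
\begin{equation}\label{iota}
\|\zeta\|_\iota=|\zeta|_{C^r}+\iota|\zeta|_{H^N},\qquad
\|(\psi,B)\|_\iota=|\pp\psi|_2+|B|_2+|\nabla\psi|_{C^{r-1}}+\iota|\nabla\psi|_{H^{N-1}} .
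\end{equation}

\begin{prop}\label{laplace}
(i) Let $s>1+d/2$. The operator $(\psi,B)\mapsto(V,w)$, from $\dot H^s\times L^2$ to $H^{s-1}$, is a bounded holomorphic function of $(\zeta,b_1)$ in a ball of $H^s\times W^{1,\infty}$ centered at $0$.

\noindent(ii) Let $\tilde\zeta=\zeta$. The solution of \eqref{variational} depends holomorphically on $(\zeta,b_1)$ in a ball $\|\zeta\|_\iota+|b_1|_{W^{1,\infty}}<c$, and
\[
\|\nabla_{x,z}\phi\|_{L^2(\Omega_0)}+\|\nabla_{x,z}\phi\|_{C^{r-1}(\bar{\mathcal S})}+\iota\|\nabla_{x,z}\phi\|_{H^{N-1}(\mathcal S)}\lesssim\|(\psi,B)\|_\iota .
\]
The radii and the bounds depend only on $s$, $N$ and $M$.
\end{prop}

\begin{proof}
Let $\mathbb Y=H^{s-1/2}(\mathcal S)$ in case (i), where we take $\tilde\zeta=e^{z\langle D\rangle}\zeta$. In case (ii), let $\mathbb Y=C^{r-1}(\bar{\mathcal S})\cap H^{N-1}(\mathcal S)$, with weight $\iota$ on the second norm. By the tame product estimate, $\mathbb Y$ is a Banach algebra embedded in $L^\infty$, uniformly in $\iota$. So $Q$ is holomorphic and small in $\mathbb Y\cap L^\infty(\Omega_0)$, and it vanishes for $-5h_*<z<-2h_*$.

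We first replace $Q\nabla_{x,z}\phi$ in \eqref{variational} by a given field $\mathbf F\in L^2(\Omega_0)\cap\mathbb Y$ which vanishes in this layer. The Lax-Milgram theorem, with the lifting $e^{z|D|}\psi$, bounds $\nabla_{x,z}\phi$ in $L^2(\Omega_0)$ by $C(M)(|\pp\psi|_2+|B|_2+\|\mathbf F\|_{L^2})$. Since $\phi$ is harmonic near $z=-3h_*$, the Sobolev and Schauder estimates for the Laplacian, in the interior and at the flat boundary $z=0$, bound $\nabla_{x,z}\phi$ in $\mathbb Y$. A Neumann series in $L^2(\Omega_0)\cap\mathbb Y$ then solves \eqref{variational}. In case (i) we take the trace on $z=0$.
\end{proof}

\section{The Dirichlet-Neumann operator}\label{a:DN}

\subsection{Main properties}

For $\theta\in L^2$, let $\phi$ solve \eqref{variational} with $Q=0$, $B=0$ and $\psi=\pp^{-1}\theta$. We define the velocity at the bottom $\TT\theta=\nabla_{x,z}\phi|_{z=-h_0}$. We use the classical shape derivative formulas (Appendix B.3 in \cite{Me}; see also \cite{La,Ig})
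\begin{equation}\label{shape}
d_\zeta\big(G\psi+\GNN B\big)\cdot\eta=-G(w\eta)-\nabla\cdot(V\eta),\qquad d_bG[0,b_0]\cdot k=-\pp\TT^*k\TT\pp .
\end{equation}
The second one is Hadamard's formula. In \cite{Me} it reads $d_bG\psi\cdot k=\GNN\nabla\cdot(k\,\nabla\phi|_{z=-h_0})$. The two forms agree because the adjoint of $\GNN$ is the trace of $\phi$ at the bottom, where $\partial_z\phi=\nabla b_0\cdot\nabla\phi$.

\begin{prop}\label{rest}
We have $G[0,b_0]=\pp\MM\pp$, where $\MM$ is selfadjoint on $L^2$, $c\le\MM\le C$, and $\MM^{\pm1}-1$ are smoothing. For all $k$, $\TT$ maps $H^{-k}$ to $L^2\cap L^\infty$, and
\[
[\partial_j,\MM]=-\TT^*(\partial_jb_0)\TT .
\]
If $\zeta$ and $b_1$ are small in $W^{1,\infty}$, then $G[\zeta,b]=\pp(\MM+\MM')\pp$ with $\|\MM'\|_{L^2\to L^2}\lesssim|(\zeta,b_1)|_{W^{1,\infty}}$. All the bounds depend on $b_0$ only through $M$.
\end{prop}

\begin{proof}
The quantity $(G[\zeta,b]\psi,\psi)$ is the minimum of $\int_{\Omega_0}(1+Q)\nabla_{x,z}\phi\cdot\nabla_{x,z}\phi$ among the extensions of $\psi$. For $Q=0$ it lies between the corresponding minima on two flat strips, which are comparable to $|\pp\psi|_2^2$. This gives the bounds on $\MM$, and by polarization the bound on $\MM'$.

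We write $\phi=\vartheta_1e^{z|D|}(1-\chi(D))\psi+\phi'$. The function $\phi'$ has trace $\chi(D)\psi$, and its Laplacian is supported in $-2h_*\le z\le-h_*$. So $\nabla_{x,z}\phi'$ is bounded in $L^2(\Omega_0)\cap H^k(\mathcal S)$ by $C_k|\theta|_{H^{-k}}$. It follows that $(1-\chi(D))(\MM-1)$ is smoothing. By symmetry $\MM-1$ is smoothing, and then so is $\MM^{-1}-1=(1-\MM)+(\MM-1)\MM^{-1}(\MM-1)$. The bottom is uniformly $C^{2,1/2}$, so the local Schauder estimate for the Neumann problem gives
\begin{equation}\label{local}
|\TT\theta(x)|\lesssim\|\nabla_{x,z}\phi\|_{L^2(\Omega_0\cap\{|\cdot-x|<1,\ z<-2h_*\})} .
\end{equation}
In this region $\phi=\phi'$, and the bounds on $\TT$ follow. Finally, by translation invariance, $[\partial_j,G[0,b_0]]=d_bG[0,b_0]\cdot\partial_jb_0$.
\end{proof}

\subsection{Low frequency estimates}

\begin{prop}\label{dimtwo}
Let $d=2$, $R\ge1$ and $\|\theta\|_R^2=R^{-8/5}|\theta|_2^2+R^{2/5}|\pp\MM\theta|_2^2$. Then for all $k$,
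\[
|\TT\theta|_\infty+|\chi(D)\nabla\pp^{-1}\theta|_{W^{k,\infty}}\lesssim\|\theta\|_R .
\]
\end{prop}

\begin{proof}
We adapt the argument of L. Piccinini and S. Spagnolo (\cite{PS}). Let $g=\pp\MM\theta=G[0,b_0]\psi$. Fix $x_0$, and let $y(s)$ be the $L^2$ norm of $\nabla_{x,z}\phi$ on $\Omega_0\cap\{|x-x_0|<s\}$. Let $\Sigma_s$ be the lateral boundary of this cylinder, and let $h_\pm(s)$ be the maximum and the minimum of $h_0$ on the circle $|x-x_0|=s$. Let $\bar\phi(x)$ be the mean of $\phi$ over $-1/M<z<0$, and $c_s$ the mean of $\bar\phi$ on the circle. Green's formula gives
\[
y(s)^2=\int_{\Sigma_s}(\phi-c_s)\partial_s\phi+\int_{|x-x_0|<s}(\psi-c_s)g .
\]
For $s\ge1$, Poincar\'e's inequality bounds the last term by $Cs\,y(s)|g|_2$. On $\Sigma_s$, the function $\phi$ and its vertical means differ in $L^2$ by $O(\|\partial_z\phi\|_{L^2(\Sigma_s)})$. Applying Wirtinger's inequality to the mean over $-h_-<z<0$, we get
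\[
\|\phi-c_s\|_{L^2(\Sigma_s)}\le\pi(s)\|\nabla_{\rm tan}\phi\|_{L^2(\Sigma_s)},\qquad\pi(s):=s\sqrt{h_+/h_-}+C .
\]
So the first term is at most $\frac12\pi(s)(y^2)'$, and $y\le\pi y'+Cs|g|_2$. By the Cauchy-Schwarz inequality,
\[
\int_1^s(h_+-h_-)\frac{ds'}{s'}\le\int_{1<|x-x_0|<s}\frac{|\nabla b_0|}{|x-x_0|}\lesssim\sqrt{\log s}.
\]
Hence $\int_1^s\pi^{-1}\ge\frac45\log s-C$. Integrating the differential inequality, we obtain $y(1)\lesssim R^{-4/5}y(R)+R^{1/5}|g|_2\lesssim\|\theta\|_R$, uniformly in $x_0$. We conclude with \eqref{local} and with
\begin{equation}\label{lowV}
\chi(D)\nabla\psi=\chi(D)\nabla\bar\phi+\nabla\chi(D)(\psi-\bar\phi),
\end{equation}
since the kernels are Schwartz functions, and $\nabla\bar\phi$ and $\psi-\bar\phi$ are controlled in $L^2_{\rm loc}$ by $\nabla_{x,z}\phi$.
\end{proof}

Let now $d=1$. For $q\in H^1(\R)+\R$, let $\Psi$ be the bounded harmonic function in $\Omega_0$ equal to $q$ at the top and to $0$ at the bottom. We put $\tilde Gq=\partial_z\Psi|_{z=0}$.

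\begin{prop}\label{dimone}
If $q=-\partial_x^{-1}\pp\MM\theta\in H^1$, then $\tilde Gq=\partial_x\pp^{-1}\theta$. For all $q\in H^1+\R$ and all $k$, with $\rho$ as in Lemma \ref{weight},
\[
|\partial_x^k\chi(D)\tilde Gq(x)|+\rho(x)^{-1/2}|\partial_x^k[\partial_x,\tilde G]q(x)|\lesssim|q(x)|+|q'|_2 .
\]
In particular, if $\Psi_*$ corresponds to $q=1$, then $v_*:=\tilde G1\in S_0(1)$ and $v_*'\in S_0(\rho^{1/2})$.
\end{prop}

\begin{proof}
In the first claim, $\Psi$ is the stream function $\int_{-h_0}^z\partial_x\phi$. For the estimate we compare with $\cosh((x'-x)/M)\cos(z/M)$, which is harmonic and positive in $\Omega_0$. Every bounded harmonic function $\Psi'$ then satisfies
\begin{equation}\label{barrier}
|\Psi'(x,z)|\lesssim\sup_{(x',z')\in\partial\Omega_0}e^{-|x-x'|/M}|\Psi'(x',z')| .
\end{equation}
Since $|q(x')|\le|q(x)|+|x-x'|^{1/2}|q'|_2$, we get $|\Psi(x,z)|\lesssim|q(x)|+|q'|_2$. The same bound holds for $\nabla_{x,z}\Psi$ at the bottom, by Schauder's estimate. It also holds for the $L^2$ norm of $\nabla_{x,z}\Psi$ on $\{|\cdot-x|<1\}$, by Caccioppoli's inequality for $\Psi-\vartheta_1q$. Then \eqref{lowV} gives the bound on $\chi(D)\tilde Gq$.

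By density we may assume $q$ smooth. Then $[\partial_x,\tilde G]q=\partial_z\Psi'|_{z=0}$, where $\Psi'$ is $\partial_x\Psi$ minus the extension of $q'$. This harmonic function vanishes at the top and is equal to $h_0'\partial_z\Psi$ at the bottom. We apply \eqref{barrier} with $|h_0'(x')|\lesssim\langle x-x'\rangle\rho(x)^{1/2}$, and then interior estimates after an odd reflection across $z=0$. The last claim follows from $v_*'=[\partial_x,\tilde G]1$ and $v_*=\chi(D)v_*+J_1v_*'$.
\end{proof}

\subsection{Paralinearization}

We follow \cite{AM,ABZ}. We give the proof because we need a holomorphic remainder, with bounds uniform in $\iota$ and in the bottom.

\begin{prop}\label{para}
Let $\ell$ be given by \eqref{ell}, $\omega=\psi-T_w\zeta$ and $f_1=w-V\cdot\nabla\zeta+T_V\cdot\nabla\zeta-T_\ell\omega$. In a complex ball $\|\zeta\|_\iota+|b_1|_{W^{1,\infty}}<c$, $f_1$ is holomorphic with values in $H^N$, and
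\[
|f_1|_{H^N}+|(V,w)|_{H^{N-1}}\lesssim\iota^{-1}\|(\psi,B)\|_\iota .
\]
\end{prop}

\begin{proof}
By Proposition \ref{laplace}, $f_1$ is holomorphic with values in $L^2$, so it is enough to prove the bound. We take $\|(\psi,B)\|_\iota=1$ and $\tilde\zeta=\zeta$. In what follows, all the H\"older norms are $O(1)$ and all the Sobolev norms are $O(1/\iota)$. Let $\gamma=1+|\nabla\zeta|^2$. For $-h_*<z<0$,
\[
\gamma\partial_z^2\phi+\Delta\phi-2\nabla\zeta\cdot\nabla\partial_z\phi-\Delta\zeta\,\partial_z\phi=0,
\]
and $\mathfrak b=\partial_z\phi\in C^{9/4}$. Let $\mathcal P=(1+T_{\gamma-1})\partial_z^2+\Delta-2T_{\nabla\zeta}\cdot\nabla\partial_z-T_{\Delta\zeta}\partial_z$. Bony's decomposition for $\mathcal P\phi$, and Leibniz's rule for $\mathcal PT_{\mathfrak b}\zeta$, show that both are equal to
\[
T_{\mathfrak b}\Delta\zeta+2T_{\nabla\mathfrak b}\cdot\nabla\zeta-2T_{\partial_z\mathfrak b\nabla\zeta}\cdot\nabla\zeta\qquad\text{modulo }L^2_zH^N .
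\]
So $\tilde\phi=(1-\chi(D))\phi-T_{\mathfrak b}\zeta$ satisfies $\mathcal P\tilde\phi\in L^2_zH^N$. We also know that $\tilde\phi\in L^2_zH^N\cap H^2_zH^{N-2}$ and $\tilde\phi|_{z=0}\in H^N$. The operator $\mathcal P$ is a small perturbation of the Laplacian, from $L^2_zH^{s+2}\cap H^2_zH^s$ to $L^2_zH^s$, for $s=N-2$ and $s=N-3/2$. Its Dirichlet problem is thus uniquely solvable in both spaces. After a cutoff in $z$, we deduce that $\nabla_{x,z}\tilde\phi\in L^2_zH^{N-1/2}$ for $z>-h_*/2$.

Let $A_\pm=(i\nabla\zeta\cdot\xi\pm\ell)/\gamma$. By symbolic calculus, $\mathcal P$ differs from $(1+T_{\gamma-1})(\partial_z-T_{A_-})(\partial_z-T_{A_+})$ by an operator of order one in $(x,z)$. Hence $y=(\partial_z-T_{A_+})\tilde\phi$ and $(\partial_z-T_{A_-})y$ are in $L^2_zH^{N-1/2}$. Up to an operator of order zero, $\partial_z-T_{A_-}$ is a small first order perturbation of $\partial_z+\langle D\rangle$. After another cutoff, the maximal regularity of this operator gives $y\in L^2_zH^{N+1/2}\cap H^1_zH^{N-1/2}$ near $z=0$. So $y|_{z=0}\in H^N$, that is, $w=T_{A_+}\omega$ modulo $H^N$. In particular $w,V\in H^{N-1}$. Still modulo $H^N$, we have $V=\nabla\omega-T_{\nabla\zeta}w$ and
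\[
w-V\cdot\nabla\zeta+T_V\cdot\nabla\zeta=T_\gamma w-T_{\nabla\zeta}\cdot\nabla\omega=T_{\gamma A_+-i\nabla\zeta\cdot\xi}\,\omega=T_\ell\omega .\qedhere
\]
\end{proof}

\section{Useful estimates}\label{a:estimates}

The paradifferential operators $T_e$ are defined as in Section 2 of \cite{ABZ2}, with even cutoffs, one of which removes the low frequencies of the argument. We put $\RR(y,y')=yy'-T_yy'-T_{y'}y$. The symbol of $\RR$ is supported where the two frequencies are comparable or both bounded. The following facts can be found in the same reference.

\begin{prop}
If $e$ is a symbol of order $m$, bounded in $x$, then $T_e$ is of order $m$. If $e,e'$ are of orders $m,m'$ and Lipschitz in $x$, then $T_eT_{e'}-T_{ee'}$ is of order $m+m'-1$. It is of order $-2$ if $e,e'\in W^{2,\infty}$ are functions. The norms are bounded by the corresponding seminorms of $e$, or by the products of those of $e$ and $e'$. If $s+s'>0$, then $\RR$ maps $C^s\times H^{s'}$ to $H^{s+s'}$. If $y\in L^2$, then $T_y$ is of order $d/2$.
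\end{prop}

We use weights $m(x,\xi)$ which are products of powers of $\jxi$, $\rho$, $\nu$ and $\varpi$, times a positive number. We write $e\in S(m)$ if
\[
|\partial_x^\alpha\partial_\xi^{\alpha'}e|\le C_{\alpha,\alpha'}\,m\,\jxi^{\frac{15}{16}|\alpha|-|\alpha'|}\qquad\text{for all }\alpha,\alpha',
\]
and $e\in S_0(m)$ if this holds without the factor $\jxi^{\frac{15}{16}|\alpha|}$. The constants have to be uniform with respect to time and to the small parameters. We put $\Op(e)=e(x,D)$, and we denote by $e\#e'$ and $e^*$ the symbols of the product and of the adjoint. Our weights are uniformly admissible for the metric $\jxi^{15/8}dx^2+\jxi^{-2}d\xi^2$. So the calculus of Sections 18.5 and 18.6 in \cite{Ho} applies.

\begin{prop}
If $e\in S(1)$, then $\Op(e)$ is bounded on $L^2$. If $e\in S(m)$ and $e'\in S(m')$, then for all $n\ge0$,
\[
e\#e'-\sum_{|\alpha|<n}\frac1{\alpha!}\partial_\xi^\alpha e\,D_x^\alpha e'\in S(mm'\jxi^{-n/16}),\qquad
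e^*-\sum_{|\alpha|<n}\frac1{\alpha!}\partial_\xi^\alpha D_x^\alpha\bar e\in S(m\jxi^{-n/16}).
\]
Each bound involves finitely many seminorms.
\end{prop}

Taking $n=16$, we see that if in addition $\nabla_xe'\in S(m')$, then
\begin{equation}\label{comm}
e\#e'-ee'\in S(mm'\jxi^{-1}),\qquad e'^*-\overline{e'}\in S(m'\jxi^{-1}).
\end{equation}

{\small
\begin{thebibliography}{99}
\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily. On the water-wave equations with surface tension. \emph{Duke Math. J.} 158, 2011.
\bibitem{ABZ2} T. Alazard, N. Burq and C. Zuily. On the Cauchy problem for gravity water waves. \emph{Invent. Math.} 198, 2014.
\bibitem{AM} T. Alazard and G. M\'etivier. Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves. \emph{Comm. Partial Differential Equations} 34, 2009.
\bibitem{AL} B. Alvarez-Samaniego and D. Lannes. Large time existence for 3D water-waves and asymptotics. \emph{Invent. Math.} 171, 2008.
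\bibitem{BD} M. Berti and J.-M. Delort. \emph{Almost global solutions of capillary-gravity water waves equations on the circle}. Springer, 2018.
\bibitem{BM} D. Bresch and G. M\'etivier. Anelastic limits for Euler-type systems. \emph{Appl. Math. Res. Express}, 2010.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao. Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$. \emph{Comm. Pure Appl. Math.} 57, 2004.
\bibitem{Do} S. Doi. On the Cauchy problem for Schr\"odinger type equations and the regularity of solutions. \emph{J. Math. Kyoto Univ.} 34, 1994.
\bibitem{FM} T. Fradin and B. Melinand. Large-time existence for the gravity water waves equations. arXiv:2611.32994, 2026.
\bibitem{HIT} B. Harrop-Griffiths, M. Ifrim and D. Tataru. Finite depth gravity water waves in holomorphic coordinates. \emph{Ann. PDE} 3, 2017.
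\bibitem{Ho} L. H\"ormander. \emph{The analysis of linear partial differential operators III}. Springer, 1985.
\bibitem{Ig} T. Iguchi. A mathematical analysis of tsunami generation in shallow water due to seabed deformation. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 141, 2011.
\bibitem{LMMT} B. Langella, A. Maspero, F. Murgante and S. Terracina. Transfer of energy for pure-gravity water waves with constant vorticity. arXiv:2604.08343, 2026.
\bibitem{La} D. Lannes. Well-posedness of the water-waves equations. \emph{J. Amer. Math. Soc.} 18, 2005.
\bibitem{Me} B. Melinand. A mathematical study of meteo and landslide tsunamis: the Proudman resonance. \emph{Nonlinearity} 28, 2015. We follow the numbering of arXiv:1503.07028.
\bibitem{MG} B. M\'esognon-Gireau. The Cauchy problem on large time for the water waves equations with large topography variations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34, 2017.
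\bibitem{Pe} D. H. Peregrine. Interaction of water waves and currents. \emph{Adv. Appl. Mech.} 16, 1976.
\bibitem{PS} L. C. Piccinini and S. Spagnolo. On the H\"older continuity of solutions of second order elliptic equations in two variables. \emph{Ann. Scuola Norm. Sup. Pisa} 26, 1972.
\bibitem{Ra} J. Ralston. Gaussian beams and the propagation of singularities. In \emph{Studies in partial differential equations}, MAA Stud. Math. 23, 1982.
\bibitem{Sh} J. Shatah. Normal forms and quadratic nonlinear Klein-Gordon equations. \emph{Comm. Pure Appl. Math.} 38, 1985.
\bibitem{Su} H. J. Sussmann. On the gap between deterministic and stochastic ordinary differential equations. \emph{Ann. Probab.} 6, 1978.
\bibitem{Ta} M. E. Taylor. \emph{Pseudodifferential operators and nonlinear PDE}. Birkh\"auser, 1991.
\bibitem{Wa} X. Wang. Global solution for the 3D gravity water waves system above a flat bottom. \emph{Adv. Math.} 346, 2019.
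\bibitem{Wu1} S. Wu. Well-posedness in Sobolev spaces of the full water wave problem in 2-D. \emph{Invent. Math.} 130, 1997.
\bibitem{Wu2} S. Wu. Well-posedness in Sobolev spaces of the full water wave problem in 3-D. \emph{J. Amer. Math. Soc.} 12, 1999.
\bibitem{Zh} F. Zheng. Long-term regularity of 2D gravity water waves. arXiv:2206.10350, 2022.
\end{thebibliography}}

\end{document}
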